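\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\JJ}{\mathcal J}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\T}{\mathrm T}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Homomorphisms from nuclear to pure C*-algebras}
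\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every homomorphism from a separable nuclear C*-algebra to a pure C*-algebra whose quasitraces are traces is $\ZZ$-stable. We use this to classify such homomorphisms by their traces and their restriction to a subalgebra that carries the KK-theory of the ideals. Neither simplicity nor the UCT is assumed.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $\ZZ$ is the Jiang--Su algebra (\cite{JS}), and $B_\omega$ is the ultrapower of a C*-algebra $B$ along a free ultrafilter on $\N$. Following \cite{Win}, $B$ is called pure if its Cuntz semigroup is almost unperforated and almost divisible. We call $B$ \emph{tracially pure} if, in addition, its lower semicontinuous 2-quasitraces are traces; for exact $B$ this is automatic. Every $\ZZ$-stable C*-algebra is pure (\cite{Ror}). So are the purely infinite C*-algebras, the II$_1$ factors, and the unital simple non-elementary C*-algebras with strict comparison by traces (\cite{Thi}). Many of these, such as the reduced C*-algebras of free groups (\cite{AGKP}), are not $\ZZ$-stable.

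In \cite{Rob}, Robert used quasitraces to classify the homomorphisms from $C_0(0,1]$ to a $\ZZ$-stable C*-algebra with no projections in its quotients, whatever its ideal structure. Here we also allow arbitrary ideal structure, but we consider general nuclear domains and drop the $\ZZ$-stability of the codomain. Our first theorem supplies the missing copy of $\ZZ$.

\begin{theorem}\label{Zstable}
Let $A$ be a separable nuclear C*-algebra and let $B$ be a tracially pure C*-algebra. Then every homomorphism $\varphi\colon A\to B_\omega$ extends to a homomorphism $A\otimes\ZZ\to B_\omega$.
\end{theorem}

The case $A=B$, $\varphi=\id$ says that separable nuclear pure C*-algebras are $\ZZ$-stable. This non-simple form of the last implication of the Toms--Winter conjecture was proved recently in \cite{OA1} (see also \cite{EHSSTW} for simple algebras). Theorem \ref{Zstable} is the same implication for morphisms: only the domain has to be nuclear, and only the codomain has to be regular. The algebras need not be simple or unital, and $\varphi$ need not be injective or full.

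Let $\T(A)$ be the cone of all lower semicontinuous traces $A_+\to[0,\infty]$, with the topology of \cite{ERS}. A \emph{morphism} $\Lambda\colon\T(B)\to\T(A)$ is a continuous additive map that preserves $0$ and multiplication by scalars in $(0,\infty)$. A homomorphism $\varphi$ induces the morphism $\T(\varphi)\colon\tau\mapsto\tau\circ\varphi$. We write $\approx$ for approximate unitary equivalence, with unitaries in the unitization. With the help of Theorem \ref{Zstable} we obtain a classification by traces.

\begin{theorem}\label{contractible}
Let $A$ be a separable nuclear C*-algebra all of whose closed ideals are KK-equivalent to $0$. Let $B$ be stable and tracially pure. Then every morphism $\T(B)\to\T(A)$ is induced by a homomorphism $A\to B$, which is unique up to $\approx$.
\end{theorem}

This is the case $A_0=0$ of the next theorem, which places no restriction on the K-theory of $A$.

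\begin{theorem}\label{relative}
Let $A_0\subseteq A$ be separable nuclear C*-algebras such that, for all closed ideals $I,I'$ of $A$,
\begin{enumerate}[(a)]
\item $(I+I')\cap A_0=(I\cap A_0)+(I'\cap A_0)$,
\item the inclusion $I\cap A_0\to I$ is a KK-equivalence.
\end{enumerate}
Let $B$ be stable and tracially pure. Let $\Lambda\colon\T(B)\to\T(A)$ be a morphism and $\beta\colon A_0\to B$ a homomorphism with $\tau\circ\beta=(\Lambda\tau)|_{A_0}$ for all $\tau$. Then there is a homomorphism $\varphi\colon A\to B$ with $\T(\varphi)=\Lambda$ and $\varphi|_{A_0}\approx\beta$, and it is unique up to $\approx$.
\end{theorem}

\begin{corollary}\label{consequences}
Let $A$ be separable and nuclear, and let $B$ be stable and tracially pure.
\begin{enumerate}[(i)]
\item Up to $\approx$, every homomorphism $A\to B$ extends uniquely to a homomorphism $A\otimes\ZZ\to B$.
\end{enumerate}
Suppose now that both $A$ and $B$ are separable, nuclear, stable and $\ZZ$-stable.
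\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item If all closed ideals of $A$ and $B$ are KK-equivalent to $0$, then every isomorphism $\T(B)\to\T(A)$ is induced by an isomorphism $A\to B$.
\item If $\alpha\colon A\to B$ is a homomorphism such that $\T(\alpha)$ is bijective and $\alpha^{-1}(I)\to I$ is a KK-equivalence for every closed ideal $I$, then $\alpha$ is approximately unitarily equivalent to an isomorphism.
\end{enumerate}
\end{corollary}

The uniqueness in (i) fails for general codomains, already when $A=\C$ (\cite{Pag}). Part (ii) contains Kirchberg's classification of $\mathcal O_2$-stable algebras (see \cite{Gab}) and the stable form of the classification of simple KK-contractible algebras in \cite{EGLN}. It also contains the classification of Razak--Jacelon stabilizations by their trace cones, asked for by Robert and obtained in \cite{OA2}. For unital simple algebras, the counterpart of (iii) is due to Schafhauser (\cite{Sch2}). None of these results, nor \cite{OA1}, is used below.

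We regard homomorphisms from $A$ as projections in a relative commutant, as in the duality of \cite{DWW}, and we study that algebra through a trace-kernel ideal, following \cite{Sch1,CGSTW}. Proposition \ref{small} is a non-simple form of property (SI) from \cite{MS}. Two results on pure algebras take the place of central sequences. The first, Proposition \ref{orth}, is modelled on the matrix diagonalization property of \cite{KR}; we claim no priority for its nuclear or purely infinite cases. The second, Lemma \ref{signs}, produces elements that act as independent random signs for all traces at once.

\section{Proof of Theorem \ref{Zstable}}

\subsection{Notation}
For $a\in B_+$ we write $\her(a)$ and $\gen a$ for the hereditary subalgebra and the closed ideal that $a$ generates, $P_a\in B^{**}$ for its support, and $[a]$ for its Cuntz class. If $a\precsim b$ and $f\geq0$ vanishes near $0$, then $f(a)=u^*u$ for some $u\in\overline{bB}$. If $a\in\gen b$ and $\eps>0$, then $[(a-\eps)_+]\leq N[(b-\eta)_+]$ for some $N$ and $\eta>0$.

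Almost unperforation means that $(n+1)x\leq ny$ implies $x\leq y$. Almost divisibility means that for $x'\ll x$ and $n\in\N$ there is $y$ with $ny\leq x$ and $x'\leq(n+1)y$. Pureness passes to quotients and ultrapowers. Dividing a cut-down of $b\in B_+$ into sufficiently many parts, one sees that a pure algebra has the following properties for every $\eps>0$.
\begin{enumerate}[(P1)]
\item There is $n\in\her(b)$ with $n^2=0$ and $(b-\eps)_+\in\gen{n^*n}$.
\item If $b\in\gen{p_1}\cap\dots\cap\gen{p_k}$, there are a positive contraction $c$ and $u_i\in\overline{p_iB}$ such that $u_i^*u_i=c$, $2[c]\ll[p_i]$ and $(b-\eps)_+\in\gen{(c-\frac12)_+}$.
\end{enumerate}

The cone $\T(B)$ is compact and Hausdorff, and $\tau_i\to\tau$ means that
\[
\limsup\tau_i((b-\eps)_+)\leq\tau(b)\leq\liminf\tau_i(b)\qquad(b\in B_+,\ \eps>0).
\]
Put $d_\tau(b)=\lim_n\tau(b^{1/n})$, $\|x\|_\tau=\tau(x^*x)^{1/2}$ and $N_\tau=\{x:\|x\|_\tau=0\}$. The function $\tau\mapsto\tau(b)$ is continuous on every set on which $d_\tau(b)$ is bounded. If $\|a-b\|\leq\eps$, then $\tau(f((a-\eps)_+))\leq\tau(f(b))$ for increasing $f$ with $f(0)=0$. Hence inequalities between traces on a separable algebra can be checked on a \emph{test set}: a countable dense set of positive contractions, closed under $a\mapsto(a-r)_+$ for rational $r>0$.

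A sequence $\sigma_n\in\T(B)$ defines a \emph{limit trace} $x\mapsto\sup_{\eps>0}\lim_\omega\sigma_n((x_n-\eps)_+)$ on $B_\omega$. We use three known facts about a tracially pure $B$.
\begin{enumerate}[(T1)]
\item If $2d_\tau(a)\leq d_\tau(b)$ for all $\tau\in\T(B)$, then $a\precsim b$ (\cite[Proposition 6.2]{ERS}).
\item If $\Lambda\colon\T(B)\to\T(A)$ is a morphism and $a\in A_+$, there is $h\in(B\otimes\KK)_+$ with $d_\tau(h)=\Lambda\tau(a)$ for all $\tau$. Indeed, this function of $\tau$ belongs to the dual cone $L(\T(B))$, whose elements are all ranks (\cite[Section 6]{ERS}, \cite[Chapter 7]{APT}).
\item Limit traces are dense among the lower semicontinuous 2-quasitraces of $B_\omega$ (\cite{APRT}). In particular, $B_\omega$ is tracially pure.
\end{enumerate}

\begin{lemma}\label{dini}
Let $\Lambda\colon\T(B)\to\T(A)$ be a morphism, $a\in A_+$ and $r>0$. Let $(F_\lambda)$ be an increasing net of lower semicontinuous homogeneous functions $\T(B)\to[0,\infty]$ with $\sup_\lambda F_\lambda(\tau)\geq\Lambda\tau(a)$ for all $\tau$. Then there is $\lambda$ with $F_\lambda(\tau)\geq\Lambda\tau((a-r)_+)$ for all $\tau$.
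\end{lemma}
\begin{proof}
Otherwise, after rescaling, there are $\tau_\lambda$ with $F_\lambda(\tau_\lambda)\leq1\leq\Lambda\tau_\lambda((a-r)_+)$. A cluster point $\tau$ satisfies $\sup F_\lambda(\tau)\leq1\leq\Lambda\tau((a-r/2)_+)$. The second inequality forces $\Lambda\tau(a)>1$, a contradiction.
\end{proof}

\subsection{Orthogonality in pure C*-algebras}
Given $p\in B_+$, a multiplier $y$ and $\eps>0$, put $R=p(\eps^2-y^*y)p$ and
\[
p[y,\eps]=pR_+p\in\her(p).
\]
The element $p'=p[y,\eps]$ has the following properties.
\begin{enumerate}[(L1)]
\item $\|yP_{p'}\|\leq\eps$, because $R_+^{1/2}RR_+^{1/2}\geq0$.
\item A representation is non-zero on $p'$ if $\|y\xi\|<\eps\|\xi\|$ for some $\xi$ in the closure of the range of $p$.
\item $[p]\leq[p']+[py^*yp]$, because $\eps^2p^2\leq R_++py^*yp$ and $[R_+]=[p']$.
\end{enumerate}
We check containment of ideals in irreducible representations, which we omit from the notation.

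\begin{lemma}\label{orthproj}
Let $B$ satisfy (P1). Let $p\in B$ be a projection, $q\in B_+$, $T$ a contractive multiplier and $\eps>0$. There are positive $p'\in pBp$ and $q'\in\her(q)$ such that $p\in\gen{p'}$, $(q-\eps)_+\in\gen{q'}$ and $\|P_{p'}TP_{q'}\|\leq2\eps$.
\end{lemma}
\begin{proof}
Let $f\in C^*(q)$ be a positive contraction acting as a unit on $(q-\eps)_+$, and let $x=pTf$. Choose $n\in\her(xx^*)$ and $\eta>0$ with $n^2=0$ and $(xx^*-\eps^2/2)_+\in\gen{(n^*n-\eta)_+}$. Put
\[
r=\min(1,n^*n/\eta),\qquad p'=(p-r-\tfrac12)_+,\qquad q'=q[(p-r)T,\eps].
\]
The norm estimate follows from (L1). In a representation where $p\neq0$ we have $\|p-r\|=1$, since either $r=0$ or $r$ annihilates the non-zero range of $n$. So $p\in\gen{p'}$.

Consider a representation where $(q-\eps)_+\neq0$. If $\|x\|<\eps$ there, then (L2) applies to a unit vector fixed by $f$. If not, $r$ fixes a unit vector $\zeta$, and $\zeta$ lies in the closure of the range of $x$. Pick $\xi$ in the range of $f$ with $pT\xi$ close to $\zeta$. Then $\|\xi\|>\frac12$ and $(p-r)T\xi=(p-r)(pT\xi-\zeta)$ is as small as we like, so (L2) applies again.
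\end{proof}

\begin{proposition}\label{orth}
Let $B$ be pure, $p,q\in B_+$, $T$ a contractive multiplier and $\eps>0$. There are positive $p'\in\her(p)$ and $q'\in\her(q)$ such that $(p-\eps)_+\in\gen{p'}$, $(q-\eps)_+\in\gen{q'}$ and $\|P_{p'}TP_{q'}\|\leq\eps$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $b\in\gen p\cap\gen q$ be positive. We find $p'\in\her(p)$ and $q'\in\her(q)$ with $(b-3\eps)_+\in\gen{p'}\cap\gen{q'}$ and $\|P_{p'}TP_{q'}\|\leq6\eps$.

By (P2) there is a positive contraction $q_0\in\her(q)$ such that $2[q_0]\ll[p]$ and $(b-\eps)_+\in\gen{q_1}$, where $q_1=(q_0-\frac12)_+$. Let $p_0=p[q_0T^*,\eps]$ and $I=\gen{p_0}$.

Let us work in $B/I$. By (L3), $[p]\leq[q_0]$, so $2[p]\leq[(p-\eta)_+]$ for some $\eta>0$. Let $g\in C^*(p)$ be a positive contraction, vanishing near $0$, that acts as a unit on $(p-\eta)_+$. There are $x_1,x_2\in\her(p)$ with $x_i^*x_j=\delta_{ij}g$ and $gx_i=x_i$. As in \cite{BC}, $v=x_1+(1-g)^{1/2}$ is an isometry. The projection $e=1-vv^*\in\her(p)$ satisfies $ex_2=x_2$, so $p\in\gen e$. Choose $0<\eta'\leq\eps$ such that $(b-2\eps)_+\in\gen{(q_1-\eta')_+}$ in $B$. Lemma \ref{orthproj} gives $e'\in\her(p)$ and $q_2\in\her(q_1)$ in $B/I$ with
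\[
p\in\gen{e'},\qquad(q_1-\eta')_+\in\gen{q_2},\qquad\|P_{e'}TP_{q_2}\|\leq2\eps.
\]

Lift $q_2$ to a positive element of $\her(q_1)\subseteq B$. After adding a positive element of $I\cap\her(q_1)$, we have $(q_1-\eta')_+\in\gen{q_2}$ in $B$. Take a positive contraction $q_3\in C^*(q_2)$ such that $(b-3\eps)_+\in\gen{q'}$, where $q'=(q_3-\frac12)_+$. Let $p'=p[q_3T^*,3\eps]$. Consider an irreducible representation where $p\neq0$. If it does not vanish on $I$, pick a unit vector $\xi$ in the range of $p_0$. If it does, pick one in the range of $e'$. In both cases $\|q_3T^*\xi\|\leq2\eps$. Hence $p\in\gen{p'}$, and Step 1 follows from (L1).

\emph{Step 2.} Let $f\in C^*(q)$ be a positive contraction acting as a unit on $(q-\eps)_+$. Put $y=fT^*$ and let $n$ be large. Start with $n$ copies of $p$, apply Step 1 to each pair for the multipliers $1$ and $y^*y$, and then apply (P2). This gives $u_1,\dots,u_n\in\overline{pB}$ and a positive contraction $c$ such that $(p-\eps)_+\in\gen{(c-\frac12)_+}$ and
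\[
u_i^*u_i=c,\qquad\|u_i^*u_j\|\leq n^{-2},\qquad\|u_i^*y^*yu_j\|\leq n^{-2}\qquad(i\neq j).
\]
Put $u=n^{-1/2}\sum u_i$, $p'=(uu^*-\frac14)_+$ and $q'=q[u^*T,\eps]$. As $\|u^*u-c\|\leq1/n$, we have $(p-\eps)_+\in\gen{p'}$. Also $\|P_{p'}TP_{q'}\|\leq2\eps$.

Consider a representation where $(q-\eps)_+\neq0$. If $\|yu_i\|\leq\eps/2$ for all $i$, then $\|yu\|<\eps$, and (L2) applies to a unit vector fixed by $f$. Otherwise, $\|yu_i\zeta\|>\eps/2$ for some $i$ and some unit vector $\zeta$. The vector $\xi=fyu_i\zeta$ satisfies
\[
\|\xi\|\geq\|u_i^*T\xi\|>\eps^2/4,\qquad\|u^*T\xi\|=\|u^*y^*yu_i\zeta\|\leq2n^{-1/2}.
\]
So (L2) applies if $n>64\eps^{-6}$. Thus $(q-\eps)_+\in\gen{q'}$. Finally, replace $\eps$ by $\eps/2$.
\end{proof}

\begin{corollary}\label{pack}
Let $B$ be tracially pure, $r,\eps>0$, and $p_j,b_j\in B_+$ for $j=1,\dots,n$. Suppose that $\tau(b_j)=0$ whenever $d_\tau((p_j-r)_+)<\infty$. Given finitely many multipliers $T$, there are $u_j\in\overline{p_jB}$ such that $u_j^*u_j=(b_j-\eps)_+$ and $\|u_i^*Tu_j\|<\eps$ for all $i\neq j$ and all these $T$.
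\end{corollary}
\begin{proof}
Repeated use of Proposition \ref{orth} gives $p_j'\in\her(p_j)$ with $(p_j-r/2)_+\in\gen{p_j'}$ and with $\|P_{p_i'}TP_{p_j'}\|$ as small as we like. If $d_\tau(p_j')<\infty$, then $\tau(b_j)=0$. So $b_j\precsim p_j'$ by (T1).
\end{proof}

\begin{lemma}\label{signs}
Let $B$ be tracially pure, $b\in B$ a positive contraction, $T_1,\dots,T_r\in B$ selfadjoint and $\delta>0$. There is a selfadjoint contraction $s\in\her(b)$ such that
\[
\sigma(b(1-s^2)b)\leq\delta d_\sigma(b),\qquad|\sigma(T_ks)|\leq\delta d_\sigma(|T_k|),
\]
each for all $\sigma\in\T(B)$ that make its right side finite.
\end{lemma}
\begin{proof}
We may assume $\delta<1$. Put $\theta=\delta/4$, $N=r+4$ and $\gamma=\theta^2/(8(N+1))$. We start from $s=0$ and repeat the following step.

Given $s$, let $g=(1-s^2)^{1/2}$, $a=gb^2g$ and $p=(a-\theta)_+\in\her(b)$. Let $\mathcal T$ consist of $1$, $T_0=g(sb^2+b^2s)g$ and the elements $gT_kg$. By almost divisibility there is a contraction $u\in\overline{pB}$ such that $c=u^*u$ satisfies $N[c]\ll[p]$ and
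\[
d_\sigma((a-2\theta)_+)\leq(N+1)\,\sigma(c(2c-1)_+)\qquad(\sigma\in\T(B)).
\]
For a large integer $K$, choose $w$ with $K[w]\leq[p]$ and $[c]\leq(K+1)[w]$. Let $p'=p[y,1/K]$, where $y^*y=\sum_{T\in\mathcal T}Tuu^*T$. By (L3), $N[c]\leq[p']+(r+2)[c]$. It follows that $2d_\sigma(c)\leq d_\sigma(p')+d_\sigma(w)$ for all $\sigma$, since $d_\sigma(w)$ is infinite whenever $d_\sigma(c)$ is. By (T1) we can write
\[
(2c-1)_+=v^*v+w',\qquad v\in\overline{p'B},\quad0\leq w'\precsim w.
\]
Then $\|u^*Tv\|\leq1/K$ for $T\in\mathcal T$. So the selfadjoint contraction $h=\frac12(vu^*+uv^*)\in\her(p)$ satisfies $|\sigma(Th)|\leq d_\sigma(|T|)/K$ for $T\in\mathcal T\setminus\{1\}$. When $d_\sigma(b)<\infty$, it also satisfies
\[
2\sigma(h^2)\geq\sigma(v^*vc)-\frac{d_\sigma(b)}K\geq\frac{\sigma(a)-2\theta d_\sigma(b)}{N+1}-\frac{2d_\sigma(b)}K.
\]

Put $s'=s+\frac12ghg$. This is a contraction, as $\pm s'\leq|s|+\frac12(1-s^2)\leq1$. Write $\Phi(s)=\sigma(b(1-s^2)b)=\sigma(a)$. Since $P_pg^2P_p\geq P_paP_p\geq\theta P_p$,
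\[
\Phi(s')=\Phi(s)-\tfrac12\sigma(T_0h)-\tfrac14\sigma(hg^2ha)\leq\Phi(s)+\frac{d_\sigma(b)}K-\frac{\theta^2}4\sigma(h^2).
\]
For large $K$ this gives $\Phi(s')-3\theta d_\sigma(b)\leq(1-\gamma)(\Phi(s)-3\theta d_\sigma(b))$. After $M$ steps, where $(1-\gamma)^M\leq\theta$, we have $\Phi\leq\delta d_\sigma(b)$. Each step changes $\sigma(T_ks)$ by at most $d_\sigma(|T_k|)/K$, and we may take $K\geq M/\delta$.
\end{proof}

\subsection{A relative commutant}
From now on $A$ is separable and nuclear, $B=B_0\otimes\KK(H)$ with $B_0$ stable and tracially pure, and $D=B_\omega$. This is no restriction in Theorem \ref{Zstable}, since an extension of $\varphi$ takes values in the hereditary subalgebra generated by $\varphi(A)$. We identify $(B_0)_\omega$ with the corner $(B_0)_\omega\otimes e_{11}$ of $D$; every Cuntz class of $D$ is represented there.

We use diagonal arguments in the following form. Let $(x^\nu)_{\nu\in\N}$ be a sequence in $D$ with uniformly bounded representatives $(x_n^\nu)_n$. A \emph{diagonal} is an element $(x_n^{\nu_n})_n$, where $\nu_n\to\infty$ along $\omega$. Consider countably many conditions on the $n$th coordinate, each of which holds, for every large $\nu$, for $\omega$-almost all $n$. They all hold for the diagonal, for almost all $n$, provided that $\nu_n$ tends to infinity slowly enough. We then speak of a \emph{slow diagonal}. The same applies to countably many sequences at once, and so to sequences of maps on a separable algebra. In particular, asymptotic norm relations become exact.

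\begin{lemma}\label{transfer}
\begin{enumerate}[(i)]
\item Let $x,y\in D_+$ and $r>0$. Suppose that for each $\eps>0$, for almost all $n$,
\begin{equation}\label{coordinate}
\sigma((x_n-\eps)_+)\leq\sigma((y_n-r/2)_+)\qquad(\sigma\in\T(B)).
\end{equation}
Then $\tau(x)\leq\tau(y)$ for all $\tau\in\T(D)$. The hypothesis holds if $\tau(x)\leq\tau((y-r)_+)$ for all $\tau\in\T(D)$.
\item Let $\Lambda\colon\T(D)\to\T(A)$ be a morphism and $a\in A_+$. Let $x,y$ be slow diagonals of $x^\nu,y^\nu\in D_+$. If an inequality on the left holds for all $\tau$ and all large $\nu$, then the one on the right holds for all $\tau$:
\begin{align*}
\tau(x^\nu)\leq\tau((y^\nu-r)_+)&\ \Longrightarrow\ \tau(x)\leq\tau(y),\\
\tau(x^\nu)\leq\Lambda\tau((a-r)_+)&\ \Longrightarrow\ \tau(x)\leq\Lambda\tau(a),\\
\Lambda\tau(a)\leq\tau((y^\nu-r)_+)&\ \Longrightarrow\ \Lambda\tau(a)\leq\tau(y).
\end{align*}
\end{enumerate}
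\end{lemma}
\begin{proof}
(i) By \eqref{coordinate}, limit traces satisfy $\tau(x)\leq\tau((y-r/4)_+)$, and (T3) gives the conclusion. If \eqref{coordinate} fails for almost all $n$, choose $\sigma_n$ that makes its right side at most $1$ and its left side at least $1$. The limit trace satisfies $\tau((y-r)_+)\leq1<\tau(x)$.

(ii) The first line follows from (i). Take a contraction $h$ as in (T2). By Lemma \ref{dini}, there are $k$ and $\eta>0$ with $\Lambda\tau((a-r)_+)\leq\tau((h^{1/k}-\eta)_+)$ for all $\tau$, which gives the second line. For the third, apply the first with $x^\nu=h^{1/k}$, for every $k$.
\end{proof}

Fix a faithful representation of $A$ on $H$ with infinite multiplicity, possibly degenerate. Through it we regard the elements of $A$ as multipliers of $B$ and of $D$. Define
\[
\CC=(D\cap A')/\{x\in D\cap A':xA=0\}.
\]
Isometries on $H$ commuting with $A$ give direct sums in $\CC$ and $D$, and we use them to identify $M_n(\CC)$ with $\CC$. If $G$ is separable and nuclear, a homomorphism $\eta\colon G\to\CC$ defines a homomorphism $\hat\eta\colon G\otimes A\to D$ by $\hat\eta(g\otimes a)=\eta(g)a$.

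Call two homomorphisms $\xi,\xi'$ from a separable algebra to $D$ \emph{equivalent} if $\xi'=V\xi V^*$ for a contraction $V\in D$ with $V^*V\xi=\xi$. A stable C*-algebra lies in the closure of the invertibles of its unitization, so $V=U|V|$ for a unitary $U\in(B^\sim)_\omega$. Equivalence is therefore the same as unitary equivalence.

\begin{lemma}\label{dictionary}
Let $\xi\colon G\otimes A\to D$ be a homomorphism.
\begin{enumerate}[(i)]
\item If $a\xi(x)=\xi(ax)$ for all $a\in A$ and all $x$, then $\xi=\hat\eta$ for a unique $\eta$.
\item In general, $\xi$ is equivalent to some $\hat\eta$.
\item $\hat\eta$ and $\hat\eta'$ are equivalent if and only if $\eta'=w\eta w^*$ for a contraction $w\in\CC$ with $w^*w\eta=\eta$.
\end{enumerate}
These statements also hold when $B_0=\C$.
\end{lemma}
\begin{proof}
Let $(g_\nu)$ and $(e_\nu)$ be approximate units of $G$ and $A$. For (i), let $\eta(g)$ be a slow diagonal of $\xi(g\otimes e_\nu)$. For (iii), if $U\hat\eta U^*=\hat\eta'$, let $w$ be a slow diagonal of $U\hat\eta(g_\nu\otimes e_\nu)=\hat\eta'(g_\nu\otimes e_\nu)U$. The converse is clear.

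For (ii), lift $a\mapsto\xi(g_\nu\otimes a)$ to completely positive contractions $A\to B$ by the Choi--Effros theorem. Each of these is a point-norm limit of maps $a\mapsto V^*aV$ with $V\in B$ a contraction (\cite{Kas}). Taking diagonals gives a contraction $V\in D$ with $\xi(x')V^*aV\xi(x)=\xi(x'ax)$. Letting $a=e_\nu$ shows that $V^*V\xi=\xi$. Expanding $|aV\xi(x)-V\xi(ax)|^2$ then shows that $V\xi V^*$ is as in (i).
\end{proof}

Fix a morphism $\Lambda\colon\T(D)\to\T(A)$. A pair $\chi=(\tau,a)\in\T(D)\times A_+$ defines a lower semicontinuous trace $\chi(x)=\tau(xa)$ on $\CC$. Put $\Lambda(\chi)=\Lambda\tau(a)$, and call $\chi$ \emph{finite} or \emph{infinite} according to this value. Define
\[
\JJ=\{x\in\CC:\chi(x^*x)=0\text{ for all finite }\chi\},\qquad\QQ=\CC/\JJ,
\]
and write $\bar x$ for the image of $x$ in $\QQ$. These do not change when $\Lambda$ is rescaled. Let $I_\tau$ be the closed ideal of $A$ generated by the $a\in A_+$ with $\Lambda\tau(a)<\infty$.

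For commuting positive elements, $(y-r)_+(a-r')_+\leq(ya-rr')_+$. So Lemma \ref{transfer}, applied on a test set, gives the following for slow diagonals $x,y$ of bounded sequences in $\CC_+$.
\begin{enumerate}[(D1)]
\item If $\chi(x^\nu)\leq\chi((y^\nu-r)_+)$ for all $\chi$ and $\nu$, then $\chi(x)\leq\chi(y)$ for all $\chi$.
\item If $\chi(x^\nu)\leq t_\nu\Lambda(\chi)$ for all finite $\chi$, where $t_\nu\to0$, then $x\in\JJ$.
\end{enumerate}

A \emph{$\Lambda$-element} is a positive contraction $m\in\CC$ with $\chi((m-r)_+)=(1-r)\Lambda(\chi)$ for all $\chi$ and all $r\in[0,1)$. Then $m-(2m-1)_+\in\JJ$, so $\bar m$ is a projection. A \emph{$\Lambda$-projection} is a projection that is a $\Lambda$-element. By Lemma \ref{dictionary} with $G=\C$, equivalence classes of homomorphisms $A\to D$ inducing $\Lambda$ correspond to Murray--von Neumann classes of $\Lambda$-projections.

\subsection{Existence of $\Lambda$-elements}
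We shall use the following device twice. Let $\tau_1,\dots,\tau_n\in\T(D)$ be densely finite on closed ideals $D_1,\dots,D_n$. Let $\tilde\tau_i$ be the normal semifinite trace on $D^{**}$ that extends $\tau_i|_{D_i}$ and is supported on $D_i^{**}$, and let $\tilde\tau=\sum\tilde\tau_i$. Given $\delta>0$, the Radon--Nikodym theorem splits the support of $\tilde\tau$ into countably many central projections $e$ such that
\begin{equation}\label{pieces}
c_{i,e}\tilde\tau(e\,\cdot)\leq\tilde\tau_i(e\,\cdot)\leq(1+\delta)c_{i,e}\tilde\tau(e\,\cdot)
\end{equation}
for some constants $c_{i,e}\geq0$. We may assume that each $e$ belongs to $D_i^{**}$ or is orthogonal to it.

\begin{proposition}\label{existence}
There is a $\Lambda$-element $m$ with the following property. For every finite set $S\subseteq D_+$ there is a selfadjoint contraction $z\in D\cap A'$ such that $\bar z^2=\bar m$, and $\tau(Tz)=0$ whenever $T\in S$, $\tau\in\T(D)$ and $\tau(T)<\infty$.
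\end{proposition}
\begin{proof}
Let $f(t)=\min(1,2t)$ and $g(t)=(2t-1)_+$, so that $fg=g$. Write $x\cdot a=a^{1/2}xa^{1/2}$. Fix finitely many positive contractions $a_i\in A$, numbers $\eps_i\in(0,1)$, and $\nu\in\N$. Put $a_{i,s}=(a_i-s\eps_i)_+$. Call a finite rank positive contraction $k$ on $H$ admissible if $\|[k,a_i]\|<1/\nu$ for all $i$. Let $\mathcal V$ be the set of pairs $(u,l)$ of non-negative vectors such that
\[
u_i\geq t\,\Tr\big((f(k)\cdot a_i-5\eps_i)_+\big),\qquad l_i\leq t\,\Tr\big((g(k)\cdot a_i-\eps_i)_+\big)
\]
for some admissible $k$, some $t>0$ and all $i$.

\emph{Step 1. If $\rho\in\T(A)$ and $l_i\leq\rho(a_{i,2})$ are finite, then $(u,l)\in\mathcal V$ for some $u$ with $u_i\leq\rho(a_{i,4})$.}

Write $CE=C_0(0,1]\otimes E$. Let $I$ be the closed ideal of $A_1=A/N_\rho$ generated by the elements of finite trace. The induced trace on $I\otimes M_{2^\infty}$ is bounded on a full hereditary subalgebra $E$. Indeed, take the one generated by $\sum2^{-n}e_n\otimes q_n$, where the contractions $e_n\geq0$ generate $I$, $d_\rho(e_n)<\infty$, and the $q_n$ are sufficiently small non-zero orthogonal projections.

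Bounded traces on the cone over a nuclear algebra are quasidiagonal (\cite[Proposition 3.2]{BCW}). Since $I\otimes M_{2^\infty}\otimes\KK\cong E\otimes\KK$, we obtain a homomorphism $CI\to\KK_\omega$ and a limit trace $(t_n\Tr)_n$ that pulls back to $x\mapsto\rho(x(1))$. This homomorphism extends to $CA_1$: precompose the associated order zero map on $I$ with compressions by a quasicentral approximate unit, and take a slow diagonal. Cones are quasidiagonal (\cite{Voi}), so we may add an embedding $C(A_1/I)\to\KK_\omega$, repeated at least $n/t_n$ times in the $n$th coordinate. The limit trace is then infinite on positive elements outside $CI$.

By Lemma \ref{dictionary} with $B_0=\C$, we get finite rank positive contractions $k_n$, commuting with $A$ along $\omega$, for which the limit trace of $(f(k_n)\cdot a-s)_+$ and of $(g(k_n)\cdot a-s)_+$ is $\rho((a-s)_+)$, for all $a\in A_+$ and $s>0$. Moreover, $\lim_\omega\|f(k_n)\cdot a\|\leq\|a+N_\rho\|$. If $\rho(a_{i,4})=0$, this bound lets us take $u_i=0$. The other inequalities hold for almost all $n$ because $s\mapsto\rho(a_{i,s})$ is strictly decreasing wherever it is finite and non-zero.

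\smallskip
By (T2), write $\Lambda\tau(a_{i,s})=F_{i,s}(\tau)=d_\tau(h_{i,s})$. A \emph{combination} is a finite family of triples $(u^j,l^j,b_j)$ with $(u^j,l^j)\in\mathcal V$ and $b_j\in D_+$. It defines the functions $U_i(\tau)=\sum_ju_i^j\tau(b_j)$ and $L_i(\tau)=\sum_jl_i^j\tau(b_j)$, where $0\cdot\infty=0$.

\emph{Step 2. There are a combination and a constant $K$ with $U_i\leq KF_{i,3}$ and $L_i\geq F_{i,3}$.}

For a primitive ideal $\mathfrak p$ of $D$, let $\tau$ be $0$ on $\mathfrak p$ and $\infty$ elsewhere. Step 1, for $\rho=\Lambda\tau$, gives $(u,l)\in\mathcal V$ such that $u_i=0$ if $h_{i,3}\in\mathfrak p$ and $l_i=1$ if $h_{i,2}\notin\mathfrak p$. As $\mathfrak p$ is prime, there is $b=(c-\eta)_+\notin\mathfrak p$ with $c\in\bigcap_{u_i\neq0}\gen{h_{i,3}}$ and $\eta>0$. Any combination of these triples, repetitions allowed, satisfies the first inequality for some $K$. The elements $b$ with $l_i=1$ generate an ideal containing $h_{i,2}$, so the supremum of the corresponding $L_i$ dominates $F_{i,2}$. Now apply Lemma \ref{dini}.

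\emph{Step 3. For every $\theta>0$ there is a combination with $U_i\leq F_{i,4}+\theta F_{i,3}$ and $F_{i,4}\leq L_i+\theta F_{i,3}$.}

We use only triples for which $d_\tau(b)$ is bounded on the compact set $K_i=\{F_{i,3}\leq1\}$ whenever $(u_i,l_i)\neq(0,0)$. Then $U_i$, $L_i$ and $F_{i,4}$ are continuous on $K_i$. By homogeneity, it suffices to arrange $U_i<F_{i,4}+\theta$ and $L_i>F_{i,4}-\theta$ on $K_i$. By the Hahn--Banach theorem, it suffices to do so after integrating against two given probability measures on each $K_i$. Their barycentres are traces $\tau_i,\tau_i'\in K_i$.

Apply \eqref{pieces} to all these traces, with the ideals $\gen{h_{i,3}}$. For each $e$, apply Step 1 to $\rho=\Lambda(\tilde\tau(e\,\cdot)|_D)$. This gives $(u^e,l^e)\in\mathcal V$ with $u_i^e\leq\tilde\tau(eP_{h_{i,4}})$, and with $l_i^e=\tilde\tau(eP_{h_{i,4}})$ whenever the latter is finite. (If it is infinite, the constants in \eqref{pieces} for $\tau_i$ and $\tau_i'$ vanish.) Choose a positive $b_e\in eD^{**}$ with $\tilde\tau(b_e)=1$. Then
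\[
\sum_eu_i^e\tilde\tau_i(b_e)\leq(1+\delta)F_{i,4}(\tau_i),\qquad(1+\delta)\sum_el_i^e\tilde\tau_i'(b_e)\geq F_{i,4}(\tau_i').
\]
Take $\delta$ small and keep finitely many $e$. Let $J_e$ be the intersection of the ideals $\gen{h_{i,3}}$ with $e\in\gen{h_{i,3}}^{**}$; for all other $i$ we have $u_i^e=l_i^e=0$. The relevant traces are densely finite on $J_e$. So we can approximate $b_e$, in their $L^1$-norms, by $(c-\eta)_+$ with $c\in J_e$ and $\eta>0$. This proves Step 3.

\emph{Step 4. Construction of $m$.}

Add $\theta$ times the combination of Step 2 to that of Step 3, where $(K+1)\theta\leq\min\eps_i$. The result satisfies $U_i\leq F_{i,0}$ and $L_i\geq F_{i,4}$. Let $k_j,t_j$ correspond to its $j$th triple. By infinite multiplicity, we may assume that the $k_j$ act on mutually orthogonal $A$-invariant subspaces. By (T2) there are positive $c_j\in(B_0)_\omega$ with $d_\tau(c_j)=t_j\tau(b_j)$. By Lemma \ref{dini}, the lower estimate survives, with $F_{i,5}$ for $F_{i,4}$, when $c_j$ is replaced by $(c_j-\eta)_+$ for a small $\eta>0$. Replace $c_j$ by $\min(1,c_j/\eta)$ and put
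\begin{equation}\label{model}
m^\nu=\sum_jf(c_j)\otimes f(k_j),\qquad m_0^\nu=\sum_jg(c_j)\otimes g(k_j).
\end{equation}
Then $m^\nu m_0^\nu=m_0^\nu$, and for all $\tau$,
\[
\tau((m^\nu\cdot a_i-5\eps_i)_+)\leq\Lambda\tau(a_i),\qquad\Lambda\tau(a_{i,5})\leq\tau((m_0^\nu\cdot a_i-\eps_i)_+).
\]
Enumerate the pairs $(a,\eps)$ with $a$ in a test set and $\eps$ rational, and use the first $\nu$ of them to construct $m^\nu$ and $m_0^\nu$. Slow diagonals $m,m_0$ commute with $A$, satisfy $mm_0=m_0$, and, by Lemma \ref{transfer}, satisfy $\chi(m)\leq\Lambda(\chi)\leq\chi(m_0)$ for all $\chi$. So $m$ is a $\Lambda$-element and $\bar m=\bar m_0$.

\emph{Step 5. Construction of $z$.}

We may take the $n$th coordinates of $m$ and $m_0$ of the form \eqref{model}, with $c_j\in B_0$. Apply Lemma \ref{signs} in $B_0$ to $b=g(c_j)$ and the elements
\[
(\id\otimes\Tr)\big((T_n-\eps)_+(1\otimes g(k_j))\big)\qquad(T\in S,\ \eps=1,\tfrac12,\dots,\tfrac1n).
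\]
Their ranks are bounded by a constant multiple of that of $(T_n-\eps)_+$. So we obtain $s_j\in\her(g(c_j))$ such that $z_n=\sum_js_j\otimes g(k_j)$ satisfies
\[
\sigma\big(g(c_j)(1-s_j^2)g(c_j)\big)\leq\tfrac1nd_\sigma(g(c_j)),\qquad|\sigma((T_n-\eps)_+z_n)|\leq\tfrac1nd_\sigma((T_n-\eps)_+).
\]
The element $z=(z_n)$ commutes with $A$, and $z^2\leq m$.

Let $m'$ have coordinates $\sum g(c_j)^2\otimes g(k_j)^4$, so that $m_0^4\leq m'\leq m$. Let $x=m'-m_0z^2m_0$. By the first estimate, $\sigma((x_n\cdot a-\eps)_+)\leq\frac1n\sigma((m_n\cdot a-\eps)_+)$. Hence $x\in\JJ$ by Lemma \ref{transfer}(i), and $\bar z^2=\bar m$.

Next, let $x^\pm=(T-\eps)_+^{1/2}(1\pm z)(T-\eps)_+^{1/2}$. For $\eta>0$ and large $n$, the second estimate gives $\sigma(x_n^\pm)\leq\sigma((x_n^\mp-\eta)_+)+2\eta d_\sigma((T_n-\eps)_+)$. By Lemma \ref{transfer}(i), $\tau(x^\pm)\leq\tau(x^\mp)+4\eta\tau(T)/\eps$. If $\tau(T)<\infty$, letting $\eta\to0$ and then $\eps\to0$ gives $\tau(Tz)=0$.
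\end{proof}

\subsection{Uniqueness modulo $\JJ$}
\begin{lemma}\label{embed}
Let $m$ be as in Proposition \ref{existence} and let $N\in\N$. Let $x\in\QQ$ be a positive contraction such that $N\Lambda(\chi)\leq\chi(x)$ and $d_\chi(x)\leq K\Lambda(\chi)$ for a constant $K$ and all finite $\chi$. Let $y\in\QQ^\sim$ satisfy $yx=0$. Then there is a contraction $v\in\QQ\bar m$ with $yv=0$ and
\[
\chi((\bar m-v^*v)^2)\leq5\Lambda(\chi)/N\qquad\text{for all finite }\chi.
\]
\end{lemma}
\begin{proof}
Lift $x$ and $m$ to positive contractions in $D\cap A'$, lift $y$, and let $m_1=(2m-1)_+$. Fix $\eps>0$ and finitely many pairs $(b_i,r_i)$, with $b_i$ in a test set and $r_i>0$ rational. Put
\[
a_i=(b_i-2r_i)_+,\qquad K_i=\{\tau\in\T(D):\Lambda\tau((b_i-r_i)_+^2)\leq1\}.
\]

\emph{Step 1. There are contractions $w_1,\dots,w_L\in\overline{xDm_1}$ with $\frac1L\sum_lw_lw_l^*\leq\frac1N$ and}
\begin{equation}\label{average}
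\frac1L\sum_l\Big(\|[w_l,a_i]\|_\tau^2+\|(1-w_l^*w_l)m_1a_i\|_\tau^2\Big)<\eps^2\qquad(\tau\in K_i).
\end{equation}

The $w_l$ will be the entries of several contractive rows of length $N$. The ranks of $xa_i$ and $m_1a_i$ are bounded on $K_i$, so the terms of \eqref{average} are continuous there. By the Hahn--Banach theorem and passage to barycentres, it suffices to treat one given $\tau_i\in K_i$ for each $i$, using a single row. By Kaplansky's density theorem, the entries of this row may be taken in $P_xD^{**}P_{m_1}$. By \eqref{pieces}, applied to the ideals generated by the elements of finite $\tau_i$-trace, it suffices to work in one summand $eD^{**}$ with the faithful trace $\tilde\tau(e\,\cdot)$, to any accuracy. Only the indices with $c_{i,e}>0$ matter.

Let $I$ be the ideal generated by these $a_i$, and put $\phi(a)=eP_{m_1}a$ and $\psi(a)=eP_xa$. If $e'\leq e$ is a central projection and $a\geq0$ lies in the Pedersen ideal of $I$, then the pair $(\tilde\tau(e'\,\cdot)|_D,a)$ is finite. Hence
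\[
N\tilde\tau(e'\phi(a))\leq\tilde\tau(e'\psi(a))<\infty.
\]
The first inequality persists for the normal extensions of $\phi$ and $\psi$ to $I^{**}$, where $\tilde\tau\psi$ is semifinite. Since $I^{**}$ is injective, Connes' theorem gives a finite dimensional subalgebra $F$, whose unit has finite trace, that nearly contains the $a_i$ in the $2$-norm of $\tilde\tau\psi$. Comparing the images of the minimal projections of $F$, we find $N$ partial isometries with initial projection $\phi(1_F)$ and orthogonal ranges that intertwine $\phi|_F$ and $\psi|_F$. They form the required row.

\emph{Step 2. We combine the $w_l$ into one contraction.}

Choose $z_1,\dots,z_L$ in turn by Proposition \ref{existence}, and put $S_l=L^{-1/2}\sum_{k\leq l}w_kz_k$ and $S=S_L$. By polarization, we can have $\tau(X^*Yz_l)=0$ for finitely many $X,Y\in D$ given before $z_l$, whenever $\|X\|_\tau,\|Y\|_\tau<\infty$. Write $a=a_i$ and $\xi=m_1a$. We can thus arrange that each of the sums
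\begin{gather*}
\sum_l[w_l,a]z_l,\qquad\sum_{k:\,k<l}z_kw_k^*w_l\xi,\qquad\sum_{k:\,k<l}w_l^*w_k\xi z_k,\\
X_1=\sum_lS_{l-1}^*w_l\xi z_l,\qquad X_2=\sum_lz_lw_l^*S_{l-1}\xi
\end{gather*}
has pairwise orthogonal terms in $L^2(\tau)$, for all $i$ and all $\tau\in K_i$. In this space $z_l\xi=\xi z_l$, $z_l^2\xi=\xi$ and $\|\xi\|_\tau\leq1$. It follows that $\|[S,a]\|_\tau\leq\eps$ and
\[
\|X_1\|_\tau^2\leq\frac1L\sum_{k,l}\|w_k^*w_l\xi\|_\tau^2\leq\frac LN,\qquad\|X_2\|_\tau^2\leq\frac1L\sum_{k,l}\|w_l^*w_k\xi\|_\tau^2\leq\frac LN.
\]
Since
\[
(S^*S-1)\xi=L^{-1/2}(X_1+X_2)-L^{-1}\sum_lz_l(1-w_l^*w_l)\xi z_l,
\]
we get $\|(1-S^*S)\xi\|_\tau\leq2N^{-1/2}+\eps$.

Let $v=S\min(1,|S|^{-1})\in\overline{xD}$. A $1$-Lipschitz function of a selfadjoint element does not increase the $2$-norms of its commutators. Apply this to $\left(\begin{smallmatrix}0&S\\S^*&0\end{smallmatrix}\right)$ and truncation to $[-1,1]$. For small $\eps$ we obtain
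\[
\|[v,a_i]\|_\tau\leq\eps,\qquad\|(1-v^*v)m_1a_i\|_\tau^2\leq5/N\qquad(\tau\in K_i).
\]

\emph{Step 3. Passage to the limit.}

Let $\eps\to0$, exhaust the pairs $(b,r)$, and let $v$ now be a slow diagonal. Note that $(b-r)_+^2\leq(b^2-r^2)_+$. By Lemma \ref{transfer}, for all $\tau$,
\[
[v,I_\tau]\subseteq N_\tau,\qquad I_\tau yv\subseteq N_\tau,\qquad\|(1-v^*v)m_1b\|_\tau^2\leq5\Lambda\tau(b^2)/N.
\]
The elements $d\in D\cap C^*(v,A)$ with $I_\tau d\cup dI_\tau\subseteq N_\tau$ for all $\tau$ form an ideal of $C^*(v,A)$. This ideal contains $[v,A]$, because $a[v,b]=[v,ab]-[v,a]b$. Let $e$ be a slow diagonal of a quasicentral approximate unit for it. Then $e$ commutes with $v$ and $A$, acts as a unit on $[v,A]$, and satisfies $eI_\tau\subseteq N_\tau$ by Lemma \ref{transfer}. So $v(1-e)\in D\cap A'$, and the image of $v(1-e)m$ in $\QQ$ is as required.
\end{proof}

\begin{proposition}\label{uniqueness}
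If $e,e'\in\QQ$ are projections with $\chi(e)=\chi(e')=\Lambda(\chi)$ for all finite $\chi$, then $e$ and $e'$ are Murray--von Neumann equivalent.
\end{proposition}
\begin{proof}
Let $m$ be given by Proposition \ref{existence} for $\Lambda/n$. Below, $\chi$ is any finite pair. We construct contractions $v_1,\dots,v_n\in e\QQ\bar m$ with orthogonal ranges, and positive contractions $x_s\in e\QQ e$ with $x_sv_j=0$ for $j\leq s$ and $\chi(x_s)\geq(n-s)\chi(m)$.

Start with $x_0=e$. Given $x_s$, apply Lemma \ref{embed} with $N=n-s$ and $y=1-e+\sum_{j\leq s}v_jv_j^*$. Let $v_{s+1}$ be obtained from the resulting $v$ by functional calculus, so that $v_{s+1}^*v_{s+1}=(2v^*v-1)_+$. Let
\[
x_{s+1}=(1-2vv^*)_+\,x_s\,(1-2vv^*)_+.
\]
The trace drops by at most $d_\chi(vv^*)\leq\chi(m)$, so the induction continues.

By the Cauchy--Schwarz inequality, the contractive row $V=(v_1,\dots,v_n)$ satisfies
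\[
\chi(\bar m\otimes1_n-V^*V)\leq\sum_{N=1}^n2\sqrt{5/N}\,\chi(m)\leq9\Lambda(\chi)/\sqrt n.
\]
Construct $V'$ in the same way for $e'$, with the same $m$. The contraction $w=V'V^*\in e'\QQ e$ satisfies $\chi(e-w^*w)=\chi(e'-ww^*)\leq18\Lambda(\chi)/\sqrt n$. Lift these contractions to $\CC$, let $n\to\infty$, and apply (D2).
\end{proof}

\subsection{Comparison of small and large elements}
Call $y\in\CC_+$ \emph{large} if there is $r>0$ such that $\chi((y-r)_+)=\infty$ for all infinite $\chi$. Every $\Lambda$-element is large. If $\gen y$ contains a large element, then $y$ is large.

\begin{lemma}\label{local}
Let $F\subseteq A^\sim$ be a finite set containing $1$, let $e\in A_+$ and let $\delta>0$. There are finitely many unital completely positive maps $\psi_j\colon A^\sim\to M_{n_j}$, positive contractions $g_j,h_j\in A$ with $g_jh_j=h_j$, rows $x_j\in M_{1,n_j}(A)$ and columns $q_j\in M_{n_j,1}(\gen{h_j})$ such that, for $a\in F$,
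\[
\|x_j^*ax_j-\psi_j(a)\otimes g_j\|<\delta,\qquad\Big\|\sum_jq_j^*(\psi_j(a)\otimes1)q_j-eae\Big\|<\delta.
\]
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the convex cone of maps $a\mapsto\sum_jq_j^*(\psi_j(a)\otimes1)q_j$ whose data satisfy the first inequality. Let $(\lambda_a)_{a\in F}$ be bounded functionals on $A$ with $\mathrm{Re}\sum_a\lambda_a(\theta(a))\geq0$ for all $\theta\in\mathcal M$. By the Hahn--Banach theorem, it suffices to deduce the same inequality for $\theta(a)=eae$.

The cone is closed under $\theta\mapsto w^*\theta w$ for $w\in A$. So the inequalities survive when the $\lambda_a$ are cut by a central projection of $A^{**}$. Take the central decomposition of a separable representation in which the $\lambda_a$ are normal. Since $\mathcal M|_F$ is separable, the inequalities hold in almost every fibre. We may therefore assume that the $\lambda_a$ are normal in a factor representation $\rho$. As $A$ is separable, $\ker\rho=\ker\sigma$ for an irreducible representation $\sigma$.

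The map $\sigma(a)\mapsto\rho(eae)$ is nuclear. A completely positive map from $\sigma(A^\sim)$ to a matrix algebra is a limit of sums of maps $V^*(\cdot)V$. Hence $a\mapsto\rho(eae)$ is a limit of sums of maps $q^*(\psi(\cdot)\otimes1)q$, where $q$ has entries in $\rho(A)$ and $\psi$ is the compression of $\sigma$ to a finite dimensional subspace.

Write an orthonormal basis of such a subspace as $\sigma(t_k)\Omega$, with $\Omega$ a unit vector and $t_k\in A$. Let $\lambda$ be the pure state given by $\Omega$. By excision (\cite{AAP}), there is a positive contraction $c\in A$ with $\lambda(c)=1$ and with all $\|c(t_k^*at_l-\lambda(t_k^*at_l))c\|$ as small as we like. Put $c'=\min(1,2c)$, $x=(t_kc')_k$, $g=c'^2$ and $h=(2c-1)_+$. These data satisfy the first inequality. Since $\rho(h)\neq0$, the ideal $\rho(\gen h)$ is strongly dense in $\rho(A)''$. So the entries of $q$ can be approximated from it, and the lemma follows.
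\end{proof}

\begin{proposition}\label{small}
If $z\in\JJ_+$ and $y\in\CC_+$ is large, then $z=s^*s$ for some $s\in\overline{y\CC}$.
\end{proposition}
\begin{proof}
Lift $y,z$ to positive elements of $D\cap A'$, and assume $\|z\|\leq1$. Let $r$ witness that $y$ is large. Choose positive contractions $y_1,y_2\in C^*(y)$ such that $y_1$ acts as a unit on $(y-r)_+$ and $y_2y_1=y_1$. Apply Lemma \ref{local} with $e$ a contraction. We may assume that $q_j$ has entries in $\gen{(h_j-r')_+}$ for some $r'>0$. Put $w_j=q_jz^{1/2}$ and $p_j=y_1h_j$.

Suppose that $d_\tau((p_j-r')_+)<\infty$. Then the pair $\chi=(\tau,(h_j-r')_+)$ satisfies $\chi((y-r)_+)<\infty$, so it is finite. Hence $\chi(z)=0$, and the entries of $w_j$ lie in $N_\tau$. Let $b_j$ be a positive contraction in the intersection of these $N_\tau$ that acts almost as a unit on the entries of $w_j$. Apply Corollary \ref{pack} in $D$ to $p_j$, $b_j$ and the entries of $x_i^*ax_j$ for $a\in F$. Put
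\[
s=\sum_jx_j(1_{n_j}\otimes u_j)w_j.
\]
Then $y_2s=s$. In $s^*as$, the terms with $i\neq j$ can be made arbitrarily small. Since $g_ju_j=u_j$, the remaining terms differ from $\sum_jw_j^*(\psi_j(a)\otimes u_j^*u_j)w_j$ by at most $\delta\|\sum_jw_j^*w_j\|\leq\delta(1+\delta)$. So, for $\delta<1$, we can achieve $\|s^*as-zeae\|<4\delta$ for all $a\in F$.

Let $F$ increase, let $e$ run through an approximate unit, and let $\delta\to0$. A slow diagonal $s$ satisfies $y_2s=s$ and $s^*as=s^*sa=as^*s=za$ for $a\in A$. Thus $|as-sa|^2=0$, and $s^*s=z$ in $\CC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Zstable}]
Let $\Lambda=\T(\varphi)$ and let $p\in\CC$ be a $\Lambda$-projection corresponding to $\varphi$. Let $m^\nu$ be a $(\Lambda/\nu)$-element. By Proposition \ref{uniqueness}, $\bar p$ is equivalent to the sum of two copies of $\bar m^\nu$ for $\nu=2$. By projectivity of the cone over $M_2$, there are contractions $u_1,u_2\in p\CC$ with $u_i^*u_j=\delta_{ij}b$, where $\bar b$ is a projection and $\chi(\bar b)=\Lambda(\chi)/2$ for finite $\chi$. We first modify $b$ so that it becomes large.

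For all $\chi$, finite or not,
\[
\chi(m^\nu)=4\chi((m^\nu-\tfrac34)_+),\qquad\chi(p)\leq8\chi((b\oplus m^\nu-\tfrac34)_+).
\]
By (D1) and (D2), a slow diagonal $m$ lies in $\JJ$ and satisfies $\chi(m)\leq4\chi((m-\frac23)_+)$ and $\chi(p)\leq8\chi((b\oplus m-\frac23)_+)$. Let $z=(2m-1)_+$. By Proposition \ref{small}, there are $s_1,s_2\in p\CC$ with $s_i^*s_j=\delta_{ij}z$. Put
\[
c=\sum_{i,j}u_i^*s_js_j^*u_i,\qquad f=(1-1000c)_+,\qquad y=fbf\oplus z.
\]
Then $\|s_j^*u_if\|<1/30$. So the Gram matrix of $(u_1f,s_1,u_2f,s_2)$ is within $1/8$ of $y\oplus y$, and $2[(y-\frac18)_+]\leq[p]$. Also $\bar y=\bar b\oplus0$.

We claim that $\chi((y-\frac13)_+)=\infty$ for every infinite $\chi$. We may assume that $\chi$ is finite on $(z-\frac13)_+=2(m-\frac23)_+$. Then $d_\chi(z)\leq2\chi(m)<\infty$ and $\chi((b-\frac23)_+)=\infty$. The element $b-b^{1/2}f^2b^{1/2}$ has trace at most $4d_\chi(z)$. Hence $\chi((fbf-\frac23)_+)=\infty$, as claimed.

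Let $g\colon[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\frac16]$ and to $1$ on $[\frac14,1]$. There are $v_1,v_2\in p\CC$ with $v_i^*v_j=\delta_{ij}g(y)$. They define a contractive order zero map $\rho\colon M_2\to p\CC p$ by $\rho(e_{ij})=v_iv_j^*$, and $p-\rho(1)\in\JJ$. The element $v_1(y-\frac14)_+v_1^*$ is large, and $\rho(e_{11})$ acts as a unit on it. Proposition \ref{small} gives $s$ with
\[
s^*s=p-\rho(1),\qquad\rho(e_{11})s=s.
\]
These relations define a unital homomorphism from the dimension drop algebra $Z_{2,3}$ to $p\CC p$ (\cite[Proposition 5.1]{RW}). So $\varphi$ extends to $A\otimes Z_{2,3}$.

This algebra is again separable and nuclear. By induction, $\varphi$ extends to $A\otimes Z_{2,3}^{\otimes\infty}$. Finally, $\ZZ$ embeds unitally in $Z_{2,3}^{\otimes\infty}$ (\cite{DT}).
\end{proof}

\section{Proofs of Theorems \ref{contractible} and \ref{relative}}
We keep the notation of the previous section. Let $G\subseteq\CC$ be separable and commutative. By Theorem \ref{Zstable} for $G\otimes A$ and Lemma \ref{dictionary}(i), the inclusion extends to $G\otimes\ZZ\to\CC$. In particular, $\CC$ satisfies (P1).

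Fix a $\Lambda$-element $m$ and let $\EE=\gen m$. By Propositions \ref{uniqueness} and \ref{small}, $\EE$ contains $\JJ$, and it is generated by $(m'-r)_+$ for any $\Lambda$-element $m'$ and any $r\in[0,1)$.

\begin{lemma}\label{exponential}
Let $e\in\QQ$ be a projection with $\chi(e)\leq K\Lambda(\chi)$ for a constant $K$ and all finite $\chi$. Then every unitary $u\in e\QQ e$ is an exponential. In particular, $K_1(\EE/\JJ)=0$.
\end{lemma}
\begin{proof}
Lift $u$ to $x\in\CC$. Let $d$ be a slow diagonal of a quasicentral approximate unit of $C^*(x)\cap\JJ$. By (D2), $d\in\JJ$, and $(1-d)x$ is a normal lift of $u$. So there is a unital copy of $\ZZ$ in $e\QQ e$ commuting with $u$. Choose $k$ in it with uniform spectral distribution on $[0,2\pi]$.

Let $\theta\colon\mathbb T\to[-\pi,\pi]$ be continuous, with $\exp(i\theta(\zeta))=\zeta$ off an arc of normalized length $\delta$. Put $h=\theta(u\exp(-ik))+k$. Bounded traces on $C^*(u)\otimes\ZZ$ are product traces, so $\chi(|u-\exp(ih)|^2)\leq4\delta\chi(e)$ for all finite $\chi$. As $\|h\|\leq3\pi$, we may let $\delta\to0$ and apply (D2). The last assertion follows because $\bar m$ is a full projection of $\EE/\JJ$.
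\end{proof}

\begin{proposition}\label{K0}
The map $p\mapsto[p]_0$ is a bijection from the Murray--von Neumann classes of $\Lambda$-projections onto the preimage of $[\bar m]_0$ under $K_0(\EE)\to K_0(\EE/\JJ)$.
\end{proposition}
\begin{proof}
The map is well defined by Proposition \ref{uniqueness}. Fix $\eps=1/100$.

\emph{Injectivity.} Suppose $[p]_0=[q]_0$. As $p$ is full in $\EE$, there is a partial isometry $w$ from $p\oplus P$ to $q\oplus P$, where $P=p\otimes1_n$ for some $n$. By Proposition \ref{uniqueness} and Lemma \ref{exponential}, we can multiply $w$ by a unitary so that $\bar w$ has the form $v\oplus\bar P$. Put $\iota=0\oplus P$ and $\iota'=w\iota$. The complements of their ranges in $q\oplus P$ are $q$ and $q'=wpw^*$. Since $\iota-\iota'$ has entries in $\JJ$, there is a positive contraction $e\in\iota M_{n+1}(\JJ)\iota$ with $\|(\iota-\iota')(1-e)\|<\eps$.

Lemma \ref{orthproj}, applied to $q$ and $q'$, and Proposition \ref{small} give $s=qs$ and $s'=q's'$ with $s^*s=s'^*s'=e$ and $\|s^*s'\|\leq2\eps$. Consider the polygonal path through
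\[
\iota,\qquad\iota(1-e)+s,\qquad\iota(1-e)+s',\qquad\iota'(1-e)+s',\qquad\iota'.
\]
For $T$ on the first or last segment, $T^*T=\iota(1-te)^2+t^2e$ with $t\in[0,1]$. On the two middle segments, $T^*T\geq\iota((1-e)^2+e/2-6\eps)$. So $T^*T$ is always invertible in the corner of $\iota$, and the range projection of $T$ varies continuously below $q\oplus P$. Hence $q\sim q'\sim p$.

\emph{Surjectivity.} Let $g\in K_0(\EE)$ lift $[\bar m]_0$. After stabilizing and conjugating by a liftable unitary, we can write $g=[P]_0-[E]_0$, where $P\in M_N(\EE^\sim)$, $E=0\oplus1_n\oplus0$, and $P-M-E\in M_N(\JJ)$ for $M=m\oplus0\oplus0$. We may assume that $P$ and $E$ share a diagonal summand $1$. Choose a positive contraction $e\in\JJ$, acting diagonally, with $\|(P-M-E)(1-e)\|<\eps^2/4$. Let
\[
y=P[(1-e)E,\eps]\in M_N(\EE).
\]

We check with (L2) that $y$ is full. Consider an irreducible representation of $\EE$. If $\|e\|>1-\eps$ there, use a vector in the common summand. If not, then $\|P-M-E\|<\eps/4$. Since $\|m\|=1$ in this representation, we can use $P\xi$ for a unit vector $\xi$ in the first summand with $m\xi$ close to $\xi$.

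By (P1), $\her(y)$ contains two orthogonal large elements $y_1,y_2$. Proposition \ref{small} gives $s\in\overline{y_1M_N(\CC)}$ with $s^*s=eE$. Let $T=PE(1-e)+s$. Then $T^*T\geq E/2$ and $\|P_{y_2}T\|\leq\eps$. So the range projection $E'\leq P$ of $T$ is equivalent to $E$, and $\|E'P_{y_2}\|<1$. The projection $p=P-E'$ lies in $M_N(\EE)$ and has class $g$. It is large, because $y_2\precsim p$. A finite $\chi$ is densely finite on $\EE/\JJ$ and so pairs with $K_0(\EE/\JJ)$; this gives $\chi(p)=\chi(\bar m)$. Thus $p$ is a $\Lambda$-projection.
\end{proof}

Now let $A_0\subseteq A$ be as in Theorem \ref{relative}. Since $B$ is stable, tensoring this inclusion with $\KK$ changes neither the trace cones nor the classes of homomorphisms, and we assume that this has been done. Define $\CC_0$, $\JJ_0$ and $\EE_0$ from the restrictions to $A_0$ of the representation and of $\Lambda$. The inclusion $D\cap A'\subseteq D\cap A_0'$ induces a homomorphism $\CC\to\CC_0$. It maps $\JJ$ to $\JJ_0$, preserves $\Lambda$-elements, and corresponds to restriction of homomorphisms.

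\begin{proposition}\label{invariance}
The map $K_*(\JJ)\to K_*(\JJ_0)$ is an isomorphism.
\end{proposition}
\begin{proof}
Let $G=C_0(\R)$ in degree one, and let $G=q\C$ in degree zero. The K-group of a C*-algebra $J$ is then $[G,J\otimes\KK]$ (\cite{Cun}). Let $E$ be either $G\otimes A$ or $G\otimes A_0$. For a closed ideal $I$ of $A$, put
\[
E(I)=E\cap(G\otimes I),\qquad J(I)=\bigcap\{N_\tau:I\subseteq I_\tau\}.
\]
Call a homomorphism $\xi\colon E\to D$ \emph{small} if $\xi(E(I))\subseteq J(I)$ for all $I$. Then $\hat\eta$ is small exactly when $\eta$ takes values in $\JJ$ (respectively $\JJ_0$). Let $\Gamma(E)$ be the Grothendieck group of the equivalence classes of small homomorphisms, under direct sum.

Call a pointwise bounded sequence of maps $\xi^\nu\colon E\to D$ \emph{asymptotically small} if it is asymptotically a homomorphism and $\mathrm{dist}(\xi^\nu(x),J(I))\to0$ for $x\in E(I)$. Its slow diagonals are small homomorphisms. To see this, let $I=\gen{(a-r)_+}$ with $a$ in a test set of $A$. Every $d\in J(I)$ satisfies $\tau(d^*d)\leq t\Lambda\tau((a-r)_+)$ for all $t>0$. By Lemma \ref{transfer}, a slow diagonal maps $E(I)$ into $N_\tau$ whenever $\Lambda\tau(a)<\infty$. These ideals $I$ generate $I_\tau$, and $I\mapsto E(I)$ preserves suprema by (a).

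\emph{Claim.} Let $\xi_s^\nu$ be pointwise continuous in $s\in[0,1]$ and asymptotically small, uniformly in $s$. Then the slow diagonals of $\xi_0^\nu$ and $\xi_1^\nu$ have the same class in $\Gamma(E)$.

Indeed, choose $0=s_0<\dots<s_N=1$, depending on $\nu$, so that consecutive maps agree within $1/\nu$ on the first $\nu$ terms of a dense sequence. The sums $\zeta^\nu=\bigoplus_{0<j<N}\xi_{s_j}^\nu$ are asymptotically small. Up to a permutation of the summands, $\xi_0^\nu\oplus\zeta^\nu$ and $\xi_1^\nu\oplus\zeta^\nu$ are asymptotically equal. Their slow diagonals are therefore equivalent, which proves the claim.

By Lemma \ref{dictionary}, $\hat\eta\mapsto[\eta]$ defines a homomorphism $\Gamma(G\otimes A)\to[G,\JJ\otimes\KK]$. Isometries commuting with $A$ embed $\JJ\otimes\KK$ in $\JJ$, so this homomorphism is onto. It is injective by the claim, applied to a homotopy that does not depend on $\nu$. The same holds for $A_0$. It remains to show that the inclusion $\iota\colon G\otimes A_0\to G\otimes A$ induces an isomorphism on $\Gamma$.

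By (a), $A_0$ is a C*-algebra over $X=\mathrm{Prim}(A)$. Dadarlat and Meyer prove in \cite{DM} that a class in E-theory over a second countable space is invertible if it is invertible over every open set. In view of (b), this says that, for $G=C_0(\R)$, the map $\iota$ has a homotopy inverse $(\gamma_t)$ among the asymptotic morphisms that asymptotically respect the ideals $E(I)$. The same follows for $G=C_0(\R^2)$. It follows for $G=q\C$ as well, because $q\C\otimes\KK$ and $C_0(\R^2)\otimes\KK$ are homotopy equivalent through asymptotic morphisms (\cite{Shu}).

For a small $\zeta$ on $G\otimes A_0$, let $\zeta\gamma$ denote a slow diagonal of $(\zeta\circ\gamma_\nu)_\nu$. By the claim, $[(\zeta\gamma)\circ\iota]=[\zeta]$, so $\iota^*$ is onto. Suppose that $\xi\iota\oplus\zeta$ and $\xi'\iota\oplus\zeta$ are unitarily equivalent. Then so are $(\xi\iota)\gamma\oplus\zeta\gamma$ and $(\xi'\iota)\gamma\oplus\zeta\gamma$, for a common slow diagonal. By the claim, $[(\xi\iota)\gamma]=[\xi]$ and $[(\xi'\iota)\gamma]=[\xi']$. So $\iota^*$ is injective.
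\end{proof}

\begin{proof}[Proof of Theorems \ref{contractible} and \ref{relative}]
Regard $\Lambda$ as a morphism on $\T(D)$, by restricting traces to $B$. By Lemma \ref{exponential}, the sequence
\[
0\to K_0(\JJ)\to K_0(\EE)\to K_0(\EE/\JJ)\xrightarrow{\partial}K_1(\JJ)
\]
is exact. So the preimage of $[\bar m]_0$ is non-empty exactly when $\partial[\bar m]_0=0$, and it is then a coset of $K_0(\JJ)$. The same holds for $A_0$. By Propositions \ref{K0} and \ref{invariance}, there is a homomorphism $\psi\colon A\to D$ that induces $\Lambda$ and extends $\beta$, and it is unique up to unitary equivalence. This gives the uniqueness statement.

For existence, lift $\psi$ to completely positive contractions $\psi_n\colon A\to B$. The elements $h$ of (T2) can now be chosen in $B$. So, by Lemma \ref{transfer} and its proof, the properties of being a homomorphism, extending $\beta$ and inducing $\Lambda$ are expressed by countably many conditions on the coordinate maps, and these conditions do not depend on $n$. Passing to a subsequence, assume that $\psi_n$ satisfies the first $n$ of them. Every further subsequence then defines a homomorphism $A\to D$ with the same three properties.

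By uniqueness, for every finite set $F\subseteq A$ and $\eps>0$, any two sufficiently late $\psi_n$ are unitarily equivalent within $\eps$ on $F$. Choosing summable tolerances, we find a subsequence whose terms, after unitary conjugation, converge pointwise to a homomorphism $\varphi\colon A\to B$. As a map into $D$, $\varphi$ is unitarily equivalent to $\psi$. Hence $\T(\varphi)=\Lambda$ and $\varphi|_{A_0}\approx\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
(i) The closed ideals of $A\otimes\ZZ$ have the form $I\otimes\ZZ$, the inclusion $I\to I\otimes\ZZ$ is a KK-equivalence, and restriction identifies $\T(A\otimes\ZZ)$ with $\T(A)$. Apply Theorem \ref{relative} to $A\subseteq A\otimes\ZZ$.

(ii) Theorem \ref{contractible} gives homomorphisms in both directions whose composites are approximately inner. Apply Elliott's intertwining argument.

(iii) Closed ideals correspond to the traces with $\tau=2\tau$, and their intersections correspond to sums. So $I\mapsto\alpha^{-1}(I)$ is a lattice isomorphism and $\alpha$ is injective. Apply Theorem \ref{relative} to $\alpha(A)\subseteq B$, with codomain $A$ and $\Lambda=\T(\alpha)^{-1}$. This gives $\varphi\colon B\to A$ with $\varphi\alpha\approx\id_A$. The uniqueness statement, with codomain $B$, gives $\alpha\varphi\approx\id_B$. Intertwining finishes the proof.
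\end{proof}

Corollary \ref{consequences}(i) says that a stable tracially pure codomain does not distinguish $A$ from $A\otimes\ZZ$. We do not know whether the dual statement holds.
\begin{question}
Let $A$ be separable and nuclear, and let $B$ be stable and tracially pure. Does the inclusion $B\to B\otimes\ZZ$ induce a bijection on approximate unitary equivalence classes of homomorphisms from $A$?
\end{question}
For exact $B$, Theorem \ref{contractible} gives a positive answer when the closed ideals of $A$ are KK-equivalent to $0$.

\end{document}
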